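# Isomorphism rigidity of random groups at every density below one half

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapovich, Schupp and Shpilrain proved that generic one-relator groups are complete and isomorphism rigid. Kapovich recently extended this to any fixed number of relators. We prove it at every density $d<1/2$, uniformly in the number of relators. At positive density we show that every nontrivial endomorphism of a random group is an inner automorphism. We also count isomorphism types. The group determines its relators up to density $1/4$ if their length is even, and up to density $1/3$ if it is odd. Both thresholds are sharp.

## 1. Introduction

Fix $k\ge2$. Put $F=F(a_1,\dots,a_k)$ and $q=2k-1$. Let $\mathcal C_n$ be the set of cyclically reduced words of length $n$, so that $q^n\le|\mathcal C_n|\le q^n+2k$. For $R\in\mathcal C_n^N$ put $G_R=F/\langle\!\langle R\rangle\!\rangle$.

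Fix $0<d<1/2$. We consider only tuples with $1\le N\le q^{dn}$. A class of such tuples is **generic** if there is $c>0$ such that, for all large $n$ and every such $N$, the class omits at most a proportion $e^{-cn}$ of $\mathcal C_n^N$. The case $N=\lfloor q^{dn}\rfloor$ is Gromov's density model [Gr].

A *relabeling* is one of the $2^kk!$ automorphisms of $F$ that permute the letters $a_i^{\pm1}$. An automorphism is *simple* if it is a relabeling composed with an inner automorphism. A homomorphism $G_R\to G_S$ is **standard** if it is induced by a simple automorphism.

### Previous results

- For $N=1$, Kapovich, Schupp and Shpilrain [KSS] proved that generic groups are *complete*, meaning that the center and the outer automorphism group are trivial. They also proved that two such groups are isomorphic only if their relators agree up to relabeling, cyclic permutation and inversion. The asymptotic number of isomorphism types was found in [KS2].
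- The strongest previous result I know is due to Kapovich [K]. It gives completeness, rigidity and the asymptotic count for each **fixed** $N$.
- Both proofs use Nielsen uniqueness [KS1], obtained by the method of [AO]. That method extends to a small density depending on $k$ [KS3]. It cannot reach all densities, because it shows that $(k-1)$-generated subgroups are free. Tsai [T] proved that $k-1$ of the generators generate the whole group once $d>1-\log_{2k-1}(2k-3)$.
- For all $0<d<1/2$, Dahmani, Guirardel and Przytycki [DGP] proved property FA, which implies that the outer automorphism group is finite. Solutions of a *fixed* system of equations in a random group are known to lift to $F$ [Ma, KMS]. The systems relevant here grow with $n$.

### New results

**Theorem A.** *For every $k\ge2$, $d<1/2$ and $\varepsilon>0$ there is a generic class $\mathcal Q$ such that the following hold for all $R\in\mathcal Q\cap\mathcal C_n^N$ and $S\in\mathcal Q\cap\mathcal C_m^M$.*

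1. *If $G_R\cong G_S$, then $n=m$, $N=M$, and every isomorphism is standard. In particular, the Cayley graphs on the given generators are isomorphic up to relabeling.*
2. *The group $G_R$ is complete. Every endomorphism with non-free image is an inner automorphism. If $N\ge q^{\varepsilon n}$, so is every nontrivial endomorphism.*
3. *Suppose $n\le m$ and $N\ge M$, and let $\theta:G_R\to G_S$ be a nontrivial homomorphism. If its image is not free, or if $N\ge q^{\varepsilon n}$, then $n=m$ and $\theta$ is standard.*

The theorem applies to all pairs in $\mathcal Q$, not just to independent samples. The bound $1/2$ cannot be increased, since above it a random group has order at most two [Gr, O1].

Let $I(n,N)$ be the number of isomorphism types among all $G_R$ with $R\in\mathcal C_n^N$. Put
$$I_0(n,N)=\frac{q^{nN}}{2^k\,k!\,N!\,(2n)^N}.$$

**Theorem B.** *For some $c>0$ the following hold as $n\to\infty$, uniformly in $1\le N\le q^{dn}$.*

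1. *Suppose $d<1/4$, or $d<1/3$ and $n$ is odd. Then tuples in $\mathcal Q$ define isomorphic groups if and only if they agree up to relabeling, reordering, cyclic permutation and inversion. Moreover $I=(1+O(e^{-cn}))I_0$.*
2. *Suppose $N=\lfloor q^{dn}\rfloor$, and either $d>1/4$ with $n$ even, or $d>1/3$ with $n$ odd. Then $I/I_0\to0$.*
3. *For every $d<1/2$ we have $\log(I/I_0)=O(Ne^{-cn})$.*

For fixed $N$, the isomorphism criterion, completeness and $I\sim I_0$ are the results of [KSS, KS2, K]. What is new is the full range of densities, the classification of homomorphisms in that range, and the two thresholds. We do not address the algorithmic statements of those papers.

The proof first shows that, after conjugation, a homomorphism sends the generators to words of length bounded independently of $n$ and $m$ (Sections 3–6). A counting argument then reduces the problem to one relator on each side (Section 7), where [KSS] applies.

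## 2. Preliminaries

For $w\in F$, write $|w|$ for its length and $\|w\|$ for its cyclic length. For an endomorphism $\alpha$ of $F$, put $|\alpha|=\max_i|\alpha(a_i)|$. The stable translation length of an isometry $g$ is $\tau(g)$. Hyperbolicity refers to the four-point condition.

Constants never depend on $n,m,N,M$. Finite intersections of generic classes are generic, and we always discard small lengths. "For generic $R,S$" means for all $R,S$ in a suitable generic class.

A property of single words is **typical** if it fails on an exponentially small proportion of $\mathcal C_n$. By Markov's inequality, all but a proportion $e^{-cn}$ of the relators of a generic tuple then have it. If $N\le q^{\varepsilon n}$ and $\varepsilon$ is small enough, all of them do.

### Quoted facts

**(F1)** [KSS, §§4, 7, 8] There is a typical set $Z$ with the following property. If $r,s\in Z$, $\alpha\in\operatorname{Aut}F$ and $\alpha(r)$ is conjugate to $s^{\pm1}$, then $\alpha$ is simple. If also $r=s$, then $\alpha$ is inner.

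**(F2)** (Greendlinger; [LS, V.4.4]) Under $C'(\lambda)$ with $\lambda\le1/6$, every nonempty reduced word representing $1$ contains more than a proportion $1-3\lambda$ of a cyclic permutation of a relator or its inverse.

**(F3)** [W] The Whitehead graph of a cyclically reduced primitive element is disconnected or has a cut vertex. Fix a reduced word $z$ containing every reduced two-letter word. Then $z$ cannot be read along the axis of a primitive element.

**(F4)** (Bounded cancellation; [BFH, Lemma 3.1]) If $\alpha\in\operatorname{Aut}F$ and the product $uv$ is reduced, then $|\alpha(uv)|\ge|\alpha(u)|+|\alpha(v)|-2k|\alpha|$.

**(F5)** [BF, Theorem 1.4] There is an absolute constant $K_0$ such that isometries $g_1,\dots,g_k$ of a geodesic $\delta$-hyperbolic space satisfy
$$\inf_x\max_i\operatorname{dist}(x,g_ix)\le\max_{i,j}\{\tau(g_i),\tau(g_ig_j)\}+K_0\delta .$$

**(F6)** In the Cayley tree of $F$, an element $g\ne1$ with axis $A_g$ moves $x$ by $\|g\|+2\operatorname{dist}(x,A_g)$. If $A_g$ and $A_h$ are disjoint, the bridge between them lies in $A_{gh}$, and $\|gh\|=\|g\|+\|h\|+2\operatorname{dist}(A_g,A_h)$. Helly's property for subtrees now gives Serre's lemma: for finitely many $g_i$, some vertex is moved by each $g_i$ at most the maximum of the numbers $\|g_i\|$ and $\|g_ig_j\|$, $i<j$.

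**(F7)** [LT, Theorem 2] For every $\gamma>0$ there is $K$ such that every planar graph with $f$ vertices can be cut into components of size at most $K$ by deleting at most $\gamma f$ vertices.

### Two observations

**(O1)** *Let $p$ be a subword of the reduced word $\alpha(r)$. There is a subword $v=x_1\cdots x_j$ of $r$ such that $p$ is the free reduction of a subword of $\alpha(x_1)\cdots\alpha(x_j)$, and $|\alpha(v)|\le|p|+2|\alpha|$.*

Indeed, the unreduced image of $r$ is a path in the tree that visits the two endpoints of $p$ in order.

A *core graph* is a finite connected folded graph, labelled by generators, with no vertex of degree one. Call it *deficient* if its rank is at most $k$ and it is not the standard $k$-petal rose.

**(O2)** *In a deficient core graph, a nonempty reduced path has at most $q^2-1$ reduced extensions by two edges.*

This is clear unless the path ends at a vertex of degree $2k$. Since $\sum(\deg-2)\le2k-2$, that vertex is the only branch point. Some petal is then subdivided, and the path can enter it through at least one end. The next edge is forced.

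### Typical words

For each fixed $\lambda>0$ and $h$, the following properties of $r\in\mathcal C_n$ are typical.

**(T1)** No word of length at least $\lambda n$ occurs at two different places in the cyclic words $r^{\pm1}$.

**(T2)** Every subword $v$ of these cyclic words with $|v|\ge\lambda n$ contains at least $\rho_h|v|$ disjoint copies of each reduced word of length at most $h$. Here $0<\rho_h<1$ depends only on $k$ and $h$.

**(T3)** No subword of these cyclic words of length $\lceil n/2\rceil$ can be read along a path using at most $\mu n$ distinct edges of a deficient core graph. Here $\mu>0$ depends only on $k$.

For (T1), each of the $O(n^2)$ possible repetitions determines at least $\lambda n/2$ letters from earlier ones.

For (T2), a block of $h+1$ letters in a random reduced word ends with a prescribed reduced word of length $h$ with conditional probability at least $(2k)^{-h-1}$. Apply Chernoff's bound and sum over subwords. Conditioning on cyclic reducedness costs a bounded factor.

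For (T3), the image of the path has rank at most $k$ and at most two leaves. There are $n^{O(1)}(2k)^{\mu n}$ such labelled graphs with a starting vertex. By (O2), each contributes $O((q^2-1)^{n/4})$ words. For small $\mu$ the total is exponentially smaller than $q^{n/2}$.

## 3. Pictures

Fix $\sigma>0$ such that
$$\kappa:=1-2d-6\sigma>0.$$
Choose it so that $\kappa>1/2$ if $d<1/4$, and $\kappa>1/3$ if $d<1/3$. In Sections 3 and 4, $S\in\mathcal C_n^N$, $G=G_S$, and $P$ is the presentation complex.

We use pictures, the duals of van Kampen diagrams [Fe, Ch. 2]. Let $\Sigma$ be a sphere with $b\le3$ holes. A *picture* on $\Sigma$ consists of disjoint discs, called vertices, and disjoint transversely oriented arcs and circles labelled by generators. Arcs end on vertices or on $\partial\Sigma$. Each vertex carries an index $i$, and its $n$ arc ends, numbered by position, spell the $i$th relator in one of the two directions.

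A picture is *reduced* if no arc joins two vertices of the same index at the same position. Such a pair can be cancelled by a homotopy. Hence, by transversality, every map $\Sigma\to P$ sending the boundary circles to edge loops is homotopic rel boundary to one given by a reduced picture.

Suppose there are $f\ge1$ vertices. An arc meeting a vertex is essential in the complement of the vertices, since otherwise an innermost arc would give a cancellation in a relator. This complement is a sphere with $f+b$ holes. So these arcs form at most $3(f+b)$ parallelism classes, which we call *bands*. A band meets a vertex in consecutive positions. The same holds at a boundary circle with cyclically reduced label.

We record the matchings made by boundedly many bands as follows. A **$K$-pattern** consists of:

- $f\le K$ cyclic rows of $n$ numbered slots, with the rows partitioned into types;
- one auxiliary row of at most $Kn$ slots;
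- a partial matching of the slots, made of at most $K$ order-preserving or order-reversing bijections between intervals, each with a sign.

We forbid matching two auxiliary slots, or two slots of the same type and position. For fixed $K$ there are $n^{O(1)}$ patterns.

A *realization* assigns distinct relator indices to the types and a word to the auxiliary row. Matched letters must be equal or inverse according to the signs.

The next lemma is Ollivier's multiplicity argument [O1]; compare [Od] for prescribed edges.

**Lemma 3.1.** *Fix $K$ and sets $\mathcal L_n$ of at most $q^{\sigma n}$ words. For generic $S$, every $K$-pattern realized with auxiliary word in $\mathcal L_n$ has at most $(d+2\sigma)nf$ matched pairs.*

*Proof.* Fix a pattern with more pairs, and fix the auxiliary word. Order the types by their multiplicities $f_1\ge\dots\ge f_t$. Put the auxiliary slots first, and order the others by type and then by position. Each matched pair has a strictly later member.

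Let $e_i$ count the positions at which some slot of type $i$ is a later member. Then $\sum f_ie_i>(d+2\sigma)n\sum f_i$. By summation by parts, some $j$ satisfies $e_1+\dots+e_j>j(d+2\sigma)n$.

Reveal the letters in order. Given the earlier types, at most $2q^{n-e_i}$ words are possible for type $i$. So the first $j$ types can be realized with probability at most
$$\prod_{i\le j}2Nq^{-e_i}\le2^Kq^{-2\sigma n}.$$
Sum over patterns and auxiliary words. ∎

For discs, the following is Ollivier's inequality [O2]. We also need annuli and pairs of pants of unbounded size.

**Proposition 3.2.** *For generic $S$, every reduced picture with $f$ vertices on a sphere with at most three holes has total boundary length at least $\kappa nf$.*

*Proof.* Assume $f\ge1$. The vertices and the bands joining them form a planar multigraph with at most $12f$ edges. Delete the vertices of valence greater than $48/\sigma$. There are at most $\sigma f/2$ of these. By (F7), deleting at most $\sigma f/2$ more leaves components of bounded size.

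Each component realizes a $K$-pattern with empty auxiliary row, where $K$ depends only on $\sigma$. At most $\sigma nf$ arcs meet deleted vertices. By Lemma 3.1, at most $(d+3\sigma)nf$ arcs in total have both ends on vertices. Therefore at least $nf-2(d+3\sigma)nf=\kappa nf$ arcs reach the boundary. ∎

**Corollary 3.3.** *There is $D\ge1$ such that the following hold for generic $S$.*

1. *$P$ is aspherical. Thus $G$ is torsion-free, $\chi(G)=1-k+N$, and the relators form a basis of the free abelian group $\langle\!\langle S\rangle\!\rangle/[F,\langle\!\langle S\rangle\!\rangle]$.*
2. *The Cayley graph is $Dn$-hyperbolic and has $Dn$-slim triangles.*
3. *If $u,v\in F$, $|u|+|v|<\kappa n$ and $g^{-1}ug=v$ in $G$, then some lift of $g$ satisfies this equation in $F$.*
4. *Suppose $g,h,gh\in G$ are conjugate to words $u,v,w$ of total length less than $\kappa n$. Then $g,h$ have lifts such that $\tilde g,\tilde h,\tilde g\tilde h$ are conjugate in $F$ to $u,v,w$.*

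*Proof.* A reduced picture with boundary length less than $\kappa n$ has no vertices, so it maps into the 1-skeleton. Applying this to spheres, annuli and pairs of pants gives (1), (3) and (4).

After rescaling the Cayley graph by $1/n$, the disc case is a linear isoperimetric inequality with constants independent of $n$. This gives (2); see [BH, III.H.2.9] or [O2]. ∎

## 4. Geometry below the scale of the relators

Hyperbolicity says nothing at scales much smaller than $n$. This section supplies the control we need there.

For $\eta>0$, call a word *periodic* if it is a subword of $uu\cdots u$ for some word $u$ of length at most $\eta n$. Let $\mathcal L_n$ consist of the reduced words of length at most $10Dn$ of the following two kinds:

- concatenations of at most nine periodic words;
- free reductions of subwords of $\alpha(x_1)\cdots\alpha(x_j)$, where $\alpha\in\operatorname{End}F$, $|\alpha|\le\eta n$, $j\le\eta n$, and the $x_i$ are letters.

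This set is closed under taking subwords and has at most $n^{O(1)}(2k)^{(k+9)\eta n}$ elements. Fix $\eta<\kappa/3$ so small that $|\mathcal L_n|\le q^{\sigma n}$ for large $n$. In this section $S$ is generic.

**Lemma 4.1.** *A nonempty reduced word whose subwords of length at most $10Dn$ all lie in $\mathcal L_n$ is nontrivial in $G$.*

*Proof.* We first show that every word in $\mathcal L_n$ is geodesic. Let $p$ be a shortest counterexample, and let $g$ be a geodesic word with the same value. By minimality, $pg^{-1}$ is cyclically reduced.

A reduced disc picture for $pg^{-1}$ has $1\le f\le20D/\kappa$ vertices. No arc has both ends on $p$, since it would enclose a nonempty proper subword of $p$ that is trivial in $G$.

Let $E$, $E_p$ and $E_g$ count the arcs joining a vertex to a vertex, to $p$ and to $g$, respectively. Lemma 3.1 with auxiliary word $p$ gives $E+E_p\le(d+2\sigma)nf$. Since $nf=2E+E_p+E_g$,
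$$|g|-|p|\ge E_g-E_p=nf-2(E+E_p)>0,$$
a contradiction.

The word in the statement therefore labels a $9Dn$-local geodesic. Such a path is not closed [BH, III.H.1.13–1.14]. ∎

Put $D_1=1+2/\kappa$.

**Lemma 4.2.** *If $g\in G$ and $D_1\tau(g)<\eta n$, then $g$ is conjugate to a word of length at most $\eta n$.*

*Proof.* Assume $g\ne1$. Choose $j$ such that the word length $l$ of $g^j$ satisfies $D_1l/j<\eta n$. Let $Y=\langle g^j\rangle\backslash\widetilde P$. This 2-complex is a $K(\mathbb Z,1)$, so $\partial$ is injective on its 2-chains. The group $H=\langle g\rangle/\langle g^j\rangle$ has order $j$ and acts freely on its cells. All chains below are finite and integral.

A geodesic from $1$ to $g^j$ projects to a loop $\gamma$ of length $l$ generating $H_1(Y)$. The $H$-translates of a path from $1$ to $g$ form an invariant cycle $\omega$ in the same class. Write $\gamma=\omega+\partial c$.

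For $h\in H$, the loops $\gamma$ and $h\gamma$ are freely homotopic. Project a homotopy to $P$, replace it by a reduced annular picture, and lift back. This gives a 2-chain with boundary $h\gamma-\gamma$, which must be $hc-c$. By Proposition 3.2,
$$\|hc-c\|_1\le 2l/(\kappa n).$$

On each $H$-orbit $O$ of 2-cells, choose $y\in O$ minimizing $\sum_{x\in O}|c(x)-c(y)|$. Let $c_0$ be the invariant chain with constant value $c(y)$ on $O$. A minimum is at most an average, so
$$\|c-c_0\|_1\le\frac1j\sum_{h\in H}\|hc-c\|_1\le\frac{2l}{\kappa n}.$$
The cycle $\zeta=\omega+\partial c_0=\gamma-\partial(c-c_0)$ is therefore invariant, nonzero in homology, and of norm at most $D_1l$.

Being invariant, $\zeta$ is the full preimage of a cycle in $\langle g\rangle\backslash\widetilde P$. That cycle is also nonzero in homology, and its norm is at most $D_1l/j<\eta n$. Decompose it into closed edge paths. One of them is essential. Thus, after conjugating $g$, we have $g^i=u$ for some $i\ne0$ and some cyclically reduced $u$ with $0<|u|<\eta n$.

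By Corollary 3.3(3), $g$ has a lift commuting with $u$ in $F$. Write this lift as $u_0^a$, with $u=u_0^b$. Since $u_0$ has infinite order in $G$, we have $ai=b$. Hence $|u_0^a|\le|u|$. ∎

For a homomorphism $\theta:F\to G$, put
$$L(\theta)=\min_{x\in G}\max_i|x^{-1}\theta(a_i)x|_G,\qquad T(\theta)=\max_{|w|\le2}\tau(\theta(w)).$$

**Proposition 4.3.** *There is a constant $D_2$ such that $L(\theta)>\eta n$ implies $L(\theta)\le D_2T(\theta)$.*

*Proof.* By (F5), $L(\theta)\le T(\theta)+K_0Dn+1$. It therefore suffices to show that $D_1T(\theta)<\eta n$ implies $L(\theta)\le\eta n$.

For each $g_i=\theta(a_i)\ne1$, let
$$X_i=\{x\in G:|x^{-1}g_ix|_G\le\eta n\}.$$
By Lemma 4.2, Corollary 3.3(4) and (F6), these sets are nonempty and meet pairwise. We show that they have a common point.

Call a reduced path *special* if its label is a concatenation of at most three periodic words. By Lemma 4.1, a closed path made of at most three special paths has freely trivial label, so it lifts to a closed path in the tree. Thus two vertices are joined by at most one special path, and the three sides of a special triangle share a vertex.

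Call a set of vertices *convex* if any two of its points are joined by a special path inside it. By the last paragraph, intersections of convex sets are convex, and three pairwise intersecting convex sets have a common point. The same follows for any finite number of sets, by intersecting each with the last and using induction.

It remains to show that $X_i$ is convex. Let $x,y\in X_i$, and let $u,v$ be geodesic words for $x^{-1}g_ix$ and $y^{-1}g_iy$. By Corollary 3.3(3), $x^{-1}y$ has a lift $w$ with $w^{-1}uw=v$ in $F$. By (F6), $u$ moves every vertex of the tree segment $[1,w]$ by at most $\eta n$. This segment lies within $\eta n/2$ of $A_u$, so its label is a concatenation of at most three periodic words. The path from $x$ labelled $w$ is therefore special and lies in $X_i$. ∎

## 5. Bounding homomorphisms: many relators

For an isometric action of $F$ on a geodesic space with basepoint $o$, put $\ell(g)=\operatorname{dist}(o,go)$. Let $\mathcal A(C)$ be the class of such actions for which:

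- the space is $C$-hyperbolic;
- $\ell(a_i)\le1$ for all $i$;
- $\tau(w)\ge1/C$ for some $w$ with $|w|\le2$.

The use of finitely many large languages in the next lemma follows the strategy of [DGP] for trees.

**Lemma 5.1.** *Given $C$ and $0<\varepsilon<1$, there is $B$ with the following property. For generic $R$ with $N\ge q^{\varepsilon n}$, and for every action in $\mathcal A(C)$, some $r\in R$ satisfies*
$$\ell(v)\ge|v|/B-4B\quad\text{for all subwords }v\text{ of }r.\tag{1}$$

*Proof.* A *block set* is a set $A$ of cyclically reduced words with a common length $b$, a common first letter and a common last letter, such that $|A|\ge q^{(1-\varepsilon/2)b}$. We claim that each action admits a block set with
$$\ell(uv)>\max\{\ell(u),\ell(v)\}+2C+1\qquad(u,v\in A).\tag{2}$$

For any subset of $F$, condition (2) implies
$$\ell(u_1\cdots u_j)\ge j\tag{3}$$
for all products of its elements. Indeed, put $x_i=u_1\cdots u_io$. The four-point condition for $o,x_{i-1},x_i,x_{i+1}$ shows inductively that $\operatorname{dist}(o,x_{i+1})\ge\operatorname{dist}(o,x_i)+1$.

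In Steps 1 and 2, constants may depend on the action.

*Step 1: for all large $b$, there is a set $U$ of at least $cq^b$ elements of length at most $b$ satisfying (3).* By the classification of actions on hyperbolic spaces [CCMT, §3], there are two cases.

In the first case, a subgroup $F_0$ of index at most two fixes a boundary point. Its Busemann quasicharacter $\beta$ is a homogeneous quasimorphism with $|\beta|\le\ell$, and is nonzero on loxodromic elements. Let $\Delta$ be its defect, and fix $h$ with $\beta(h)\ge2\Delta+1$. At least half the elements $g$ of $F_0$ in any ball about $1$ have $\beta(g)\ge0$. The corresponding elements $gh$ have $\beta\ge\Delta+1$, so they satisfy (3).

In the second case, there are two loxodromics with disjoint pairs of endpoints. We use a ping-pong argument in the style of [AMS]. Let $x,y$ be high powers of these elements. The Gromov products $(\cdot|\cdot)$ at $o$ between distinct members of $\{x^{\pm1},y^{\pm1}\}$ are $O(1)$, independently of the power, while $\Lambda=\min\{\ell(x),\ell(y)\}$ is as large as we wish.

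Given $g$, hyperbolicity lets us choose $t\in\{x,y\}$ with $(g^{-1}|t)=O(1)$, and then $s\in\{x,y\}$ with $(s^{-1}|gt)=O(1)$. The element $u=sgt$ satisfies
$$(u|s)\ge\Lambda-O(1),\qquad(u^{-1}|t^{-1})\ge\Lambda-O(1).$$
For another such element $u'=s'g't'$ we have $(t^{-1}|s')=O(1)$, and hence $(u^{-1}|u')=O(1)$. So (2) holds when $\Lambda$ is large. The map $g\mapsto u$ is at most four-to-one and increases word length by a bounded amount. This completes Step 1.

*Step 2: the claim.* Write each $u\in U$ in reduced form as $pvp^{-1}$ with $v$ cyclically reduced. Only $O(q^{b-i})$ elements of length at most $b$ have $|p|\ge i$. So on half of $U$, the length $|p|$ is bounded independently of $b$.

By pigeonholing, at least $c'q^b/b$ elements share $p$, $|v|$, and the first and last letters of $v$. For large $b$, their middle parts $v$ form a block set $A_0$ with $\ell(v_1\cdots v_j)\ge j-2\ell(p)$.

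Products of elements of $A_0$ therefore trace uniform quasigeodesics. By the Morse lemma, $\ell(uv)\ge\ell(u)+\ell(v)-O(1)$ for $u,v\in A_0^j$, independently of $j$. For large $j$, the block set $A_0^j$ satisfies (2).

*Step 3: uniformity.* The functions $\ell$ arising from $\mathcal A(C)$ form a compact subset of $\prod_{g\in F}[0,|g|]$. Closedness follows by taking ultralimits, since $\tau(w)\ge1/C$ is equivalent to $\ell(w^j)\ge j/C$ for all $j$. Condition (2) is open. So finitely many block sets suffice for all the actions. Let $B$ be their largest word length.

For each of these sets $A$, at least $q^{(1-\varepsilon/2)(n-B)}$ words of $\mathcal C_n$ have the form $u_1\cdots u_jt$ with $u_i\in A$ and $1\le|t|\le B$. The probability that $R$ contains none is at most $\exp(-cq^{\varepsilon n/2})$.

A subword $v$ of such a relator consists of at least $|v|/B-2$ whole blocks and at most $2B$ other letters. Now (3) gives (1). ∎

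**Proposition 5.2.** *For every $0<\varepsilon<1$ there is $L_0$ with the following property. For generic $R\in\mathcal C_n^N$ and $S\in\mathcal C_m^M$ with $N\ge q^{\varepsilon n}$, every homomorphism $\theta:G_R\to G_S$ has $L(\theta)\le L_0$.*

*Proof.* Apply Lemma 5.1 with $C=\max\{1,D/\eta,D_2\}$. Put $L=L(\theta)$, assume $L>0$, and conjugate so that the minimum is attained at $1$.

Suppose $L>\eta m$. By Proposition 4.3, the action on the Cayley graph of $G_S$, rescaled by $1/L$, belongs to $\mathcal A(C)$. Every $r\in R$ acts trivially, which contradicts (1) for large $n$. Thus $L\le\eta m$.

Lift $\theta$ to $\alpha\in\operatorname{End}F$ with $|\alpha|=L$. No vertex of the tree is moved less than $L$ by all the $\alpha(a_i)$. By (F6), the action on the tree, rescaled by $1/L$, belongs to $\mathcal A(C)$. So some $r\in R$ satisfies
$$|\alpha(v)|\ge L(|v|/B-4B)$$
for all its subwords $v$. In particular $\alpha(r)\ne1$ in $F$.

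Let $p$ be a subword of $\alpha(r)$ of length at most $10Dm$. The word $v$ given by (O1) satisfies
$$|v|\le B(10Dm/L+2+4B).$$
If $L>L_0:=20BD/\eta$, then $|v|\le\eta m$ for large $m$, so $p\in\mathcal L_m$. Lemma 4.1 then says that $\alpha(r)\ne1$ in $G_S$, a contradiction. ∎

## 6. Bounding homomorphisms: few relators

**Proposition 6.1.** *There are $\varepsilon_0>0$ and $L_1$ with the following property. Let $R\in\mathcal C_n^N$ and $S\in\mathcal C_m^M$ be generic, with $n\le m$, $N\le q^{\varepsilon_0n}$ and $M\le q^{\varepsilon_0m}$. Then every homomorphism $\theta:G_R\to G_S$ with non-free image is induced, up to conjugation, by some $\alpha\in\operatorname{Aut}F$ with $|\alpha|\le L_1$.*

*Proof.* Put $h=\max\{|z|,16k+2\}$, $\rho=\rho_h$, and $\lambda=\min\{\rho/10,\mu/(15k)\}$. Two independent words of length $m$ share a cyclic subword of length $\lambda m$, up to inversion, with probability $O(m^2q^{-\lambda m})$. So for small $\varepsilon_0$ we may assume that both tuples are $C'(\lambda)$ and that all their relators satisfy (T1)–(T3).

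*Step 1: $\theta$ lifts to an automorphism.* This is the argument of [AO, KS1].

Consider finite connected labelled graphs $\Gamma$ with an epimorphism $F\to\pi_1\Gamma$ whose composite to $G_S$ is conjugate to $\theta$. Choose one with the fewest edges. Folding and pruning show that $\Gamma$ is a core graph. If it is the standard rose, we are done because $F$ is Hopfian. So suppose it is deficient.

Since the image of $\theta$ is torsion-free and not free, $\Gamma$ has rank at least two and $\pi_1\Gamma\to G_S$ is not injective. By (F2), some reduced path $p$ has a label $u$ such that $uu'$ is a cyclic permutation of a relator or its inverse, with $0<|u'|<3\lambda m$.

Cut $p$ into segments at the branch points of $\Gamma$. There are at most $3k-3$ maximal arcs in $\Gamma$. If every segment were shorter than $5\lambda m$, then $p$ would use at most $15k\lambda m\le\mu m$ edges, contrary to (T3). So some segment has length at least $5\lambda m$.

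Any other segment in the same arc reaches an end of that arc. It therefore overlaps the long segment in an initial or terminal part, which is shorter than $\lambda m$ by (T1). Hence $p=p_1ep_2$, where $e$ lies in one arc, $|e|\ge3\lambda m$, and $p_1,p_2$ use no edge of $e$.

Delete the interior of $e$, and attach a path $p'$ labelled $u'$ from the end of $p$ to its start. Sending $e$ to $p_1^{-1}p'^{-1}p_2^{-1}$ gives a $\pi_1$-surjective map to the new graph that preserves values in $G_S$. The new graph has fewer edges, a contradiction.

*Step 2: the automorphism is bounded.* Let $\alpha$ be the lift, and let $L$ be the least value of $|\cdot|$ on its outer class. By (F6), some $w$ of the form $a_i$ or $a_ia_{i'}$ has $\|\alpha(w)\|\ge L$. Project an optimal base vertex to the axis of $\alpha(a_1)$. We may then assume that $1$ lies on this axis and that $|\alpha|\le2L$.

The path from $1$ to the axis of $\alpha(a_i)$ follows the axis of $\alpha(a_1)$ and then, possibly, a bridge lying in the axis of $\alpha(a_1a_i)$. These elements are primitive. By (F3), each $\alpha(a_i)^{\pm1}$ is a concatenation of at most five words that do not contain $z$.

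Take $r\in R$. By (F2), $\alpha(r)$ contains a subword $p$ of a cyclic relator of $S$ or its inverse, with $m/2\le|p|\le m$. Let $v$ be given by (O1). Then $p$ is a concatenation of at most $5|v|$ words that do not contain $z$. By (T2), it contains at least $\rho m/2$ disjoint copies of $z$. Hence $|v|\ge\rho m/10\ge\lambda n$.

By (T2) for $r$, the word $v$ contains $j\ge\rho^2m/10$ disjoint copies of $w^{8k+1}$. Applying (F4) at their endpoints gives
$$m+4L\ge|\alpha(v)|\ge j(8k+1)L-2j\cdot4kL=jL.$$
So $L\le20/\rho^2$ for large $m$. Take $L_1=40/\rho^2$. ∎

## 7. Bounded homomorphisms

Fix $L\ge1$. Let $\mathcal E_L$ be the finite set of endomorphisms of $F$ with $|\alpha|\le L$.

**Lemma 7.1.** *There is a typical set $Z_L\subseteq Z$ with the following property. Suppose $r,s\in Z_L$, $|r|\le|s|$, $\alpha\in\mathcal E_L$ and $1\ne\alpha(r)\in\langle\!\langle s\rangle\!\rangle$. Then $\alpha$ is a simple automorphism and $\alpha(r)$ is conjugate to $s^{\pm1}$.*

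*Proof.* If $\alpha\in\mathcal E_L$ is nontrivial and not onto, the core graph of $\alpha(F)$ is deficient. By (O2), some reduced word cannot be read anywhere in it. Choose one such word for each such $\alpha$, and let $h$ bound their lengths.

Let $Z_L$ consist of the sufficiently long words in $Z$ satisfying (T1) and (T2) for this $h$ and for a constant $\lambda\le1/100$ chosen below.

Put $m=|s|$, and let $w$ be the cyclic reduction of $\alpha(r)$. Take a reduced disc picture for $w$ over the single relator $s$. It has $f\ge1$ vertices and at most $6f$ bands. By (T1), each band between vertices has fewer than $\lambda m$ arcs. Hence
$$\text{at least }0.88\,mf\text{ arcs join a vertex to the boundary.}\tag{4}$$
Put $l=\lceil m/100\rceil$. The bands reaching the boundary contain at least $0.88mf-6f(l-1)\ge0.82mf$ windows of $l$ consecutive arcs.

In particular, the cyclic word $w$ contains a subword of length $l$ of the cyclic word $s^{\pm1}$. Since $w$ labels a loop in the core graph of $\alpha(F)$, (T2) forces $\alpha$ to be onto. So $\alpha$ is an automorphism.

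Suppose $f\ge2$. Then there are more than $m$ windows, and two of them occupy the same positions of $s$. A word of length $l$ thus occurs at two different places in the cyclic words $w^{\pm1}$. Equivalently, $A_w\cap gA_w$ has length at least $l$ for some $g\notin\langle w\rangle$.

The map $\alpha^{-1}$ is a quasi-isometry of the tree with constants depending only on $L$. Therefore $A_r\cap g'A_r$ has length at least $c_Lm-O_L(1)$ for some $g'\notin\langle r\rangle$, where $c_L>0$. Since $|r|\le m$, this contradicts (T1) if $\lambda<c_L/2$.

So $f=1$, and $w$ is conjugate to $s^{\pm1}$. Apply (F1). ∎

The next lemma replaces small cancellation between different relators.

**Lemma 7.2.** *A generic $S\in\mathcal C_m^M$ has a subset $S_0$ of size at most $Mq^{-\sigma m}$ with the following property. If $\alpha\in\mathcal E_L$, $|r|\le m$ and $\alpha(r)\in\langle\!\langle S\rangle\!\rangle$, then either $\alpha(r)\in\langle\!\langle S_0\rangle\!\rangle$ or $\alpha(r)\in\langle\!\langle s\rangle\!\rangle$ for a single $s\in S$.*

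*Proof.* Let $W$ be the set of cyclic reductions of all $\alpha(r)$ with $\alpha\in\mathcal E_L$ and $|r|\le m$. It is independent of $S$, and $|W|=O(q^m)$.

Let $S_0$ consist of the relators occurring in some reduced disc picture that has boundary word in $W$ and uses at least two indices. The stated alternative is then clear, and we must bound $|S_0|$.

By Proposition 3.2, these pictures generically have at most $L/\kappa$ vertices. So they realize $K$-patterns, for a fixed $K$, with $t\ge2$ types and with every non-auxiliary slot matched.

Fix such a pattern. Regard the $tm$ pairs (type, position) as variables, and join two variables when they have matched slots. Suppose $b$ variables have a slot matched to the auxiliary row. Each remaining variable is joined to a different variable. So at most $(tm-b)/2$ components avoid those $b$ variables, and there are at most $(tm+b)/2$ components in all.

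Let $X$ be the number of $t$-tuples of reduced words that fit the pattern for some boundary word in $W$. One letter determines its whole component. Counting with and without first choosing the boundary word gives
$$X\le2^t|W|\,q^{(tm-b)/2}\qquad\text{and}\qquad X\le2^tq^{(tm+b)/2}.$$
Taking the geometric mean gives $X=O(q^{(t+1)m/2})$.

The expected number of tuples of distinct indices realizing the pattern is therefore at most
$$M^tq^{-tm}X=O\big(M(Mq^{-m/2})^{t-1}\big)=O(Mq^{-3\sigma m}).$$
Sum over the polynomially many patterns and apply Markov's inequality. ∎

The last lemma is a union bound over short descriptions, in the spirit of [KL].

**Lemma 7.3.** *There is $\xi>0$ such that the following holds for each fixed $\varepsilon>0$ and generic $R$ with $N\ge q^{\varepsilon n}$. Let $\alpha\in\mathcal E_L$, and let $U$ be a set of nontrivial words of total length at most $\xi N$. If $\alpha(F)$ has infinite image in $F/\langle\!\langle U\rangle\!\rangle$, then $\alpha(r)\notin\langle\!\langle U\rangle\!\rangle$ for at least $\xi N$ relators $r$.*

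*Proof.* Fix $\alpha$ and $U$, and let $\phi:F\to F/\langle\!\langle U\rangle\!\rangle$ be the composite. Since its image is infinite, there are letters $y,y'$ with $\phi(y)\ne\phi(y')$. Choose a letter $x\notin\{y^{-1},y'^{-1}\}$.

Pair each word of $\mathcal C_n$ beginning with $xyx$ with the word obtained by changing this $y$ to $y'$. There are at least $2q^{n-4}$ pairs, and $\phi$ kills at most one word in each. So a random relator survives with probability at least $q^{-4}$.

By Chernoff's bound, fewer than $q^{-4}N/2$ relators survive with probability at most $\exp(-q^{-4}N/8)$. There are at most $|\mathcal E_L|(2k+1)^{2\xi N+1}$ choices of $(\alpha,U)$. Take $\xi$ small. ∎

## 8. Proof of Theorem A

Decreasing $\varepsilon$ strengthens the theorem. So assume $\varepsilon<\min\{\varepsilon_0,\sigma\}$, and assume it is so small that generically all relators lie in $Z_{L_1}$ when $N\le q^{\varepsilon n}$. Then take $L_0$ from Proposition 5.2.

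Define $\mathcal Q$ by the generic conditions above, using Section 7 with $L\in\{1,L_0,L_1\}$, together with the following two conditions.

**(a)** For these $L$, all but a proportion $e^{-cn}$ of the relators lie in $Z_L$.

**(b)** No relabeling takes a relator to a conjugate of a different relator or of its inverse.

Condition (b) fails with probability $O(N^2nq^{-n})$, so $\mathcal Q$ is generic. By intersecting its translates, we make it invariant under relabelings.

**Part 3.** We show that, after conjugation, $\theta$ is induced by a simple automorphism $\alpha$ such that
$$\alpha(r)\text{ is conjugate to }s^{\pm1}\text{ for some }r\in R\cap Z,\ s\in S\cap Z.\tag{5}$$
This also gives $n=m$.

Suppose first that $N<q^{\varepsilon n}$. Then $M<q^{\varepsilon m}$, and Proposition 6.1 gives an automorphism $\alpha\in\mathcal E_{L_1}$. The set $S_0$ of Lemma 7.2 is empty because $\varepsilon<\sigma$. So each $r\in R$ satisfies $1\ne\alpha(r)\in\langle\!\langle s\rangle\!\rangle$ for some $s\in S$. Lemma 7.1 applies.

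Suppose now that $N\ge q^{\varepsilon n}$. Proposition 5.2 gives a lift $\alpha\in\mathcal E_{L_0}$. Put $U=S_0\cup(S\setminus Z_{L_0})$. Its total length is $O(mMe^{-cm})$, which is at most $\xi N$ because $M\le N$.

The image of $\theta$ is infinite, since $G_S$ is torsion-free. So the image of $\alpha(F)$ in $F/\langle\!\langle U\rangle\!\rangle$ is infinite too. By Lemma 7.3 and (a), some $r\in R\cap Z_{L_0}$ has $\alpha(r)\notin\langle\!\langle U\rangle\!\rangle$. By Lemma 7.2, $1\ne\alpha(r)\in\langle\!\langle s\rangle\!\rangle$ for some $s\in S\setminus U$. Lemma 7.1 applies again.

**The group $G_R$ is not free.** It is nontrivial by Proposition 3.2. If $N\ge k$, then $\chi(G_R)\ge1$, which rules out a nontrivial free group.

If $N<k$, the conditions of Section 6 hold. Were $G_R$ free, the non-injective epimorphism $F\to G_R$ would kill a primitive element, by Nielsen reduction [LS, I.2.12]. By (F2) and (T2), its cyclic reduction would contain $z$, contrary to (F3).

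**Part 1.** Euler characteristic gives $N=M$. Inverting the isomorphism if necessary, assume $n\le m$. Its image is not free, so Part 3 applies.

**Part 2.** Take $S=R$ in (5). Condition (b) forces $r=s$, and (F1) shows that $\alpha$ is inner. The center is trivial because $G_R$ is torsion-free, hyperbolic and not cyclic. ∎

## 9. Proof of Theorem B

Let $\Omega$ be the quotient of $\mathcal C_n$ by cyclic permutation and inversion. Every class has $2n$ members, except for classes of proper powers. There are $O(nq^{n/2})$ proper powers, so
$$|\Omega|=\frac{q^n}{2n}\big(1+O(n^2q^{-n/2})\big).$$
Since $d<1/2$, the number of subsets of $\Omega$ with at most $N$ elements is
$$(1+O(e^{-cn}))\frac{q^{nN}}{N!\,(2n)^N}.\tag{6}$$

Write $[R]\subseteq\Omega$ for the set represented by $R$. It determines $G_R$. For $R\in\mathcal Q$ it has $N$ elements, by Corollary 3.3(1), and it comes from at most $N!(2n)^N$ tuples. So the family $\mathcal Q^*$ of these sets contains all but an exponentially small proportion of the sets counted in (6).

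By (a), (b) and (F1), the group of relabelings acts freely on $\mathcal Q^*$. Let $\nu$ be the largest number of members of $\mathcal Q^*$ with the same normal closure. Theorem A gives
$$(1-O(e^{-cn}))\,I_0/\nu\ \le\ I\ \le\ (1+O(e^{-cn}))\,I_0.\tag{7}$$

**Part 1.** Let $S\in\mathcal Q$ and $r\in\mathcal C_n\cap\langle\!\langle S\rangle\!\rangle$. A reduced disc picture for $r$ has $1\le f\le1/\kappa$ vertices. If $d<1/4$, then $f=1$.

If $d<1/3$ and $n$ is odd, then $f\le2$. The number $n(f+1)$ of arc ends is even, so again $f=1$.

In both cases $r$ represents a member of $[S]$. So the normal closure determines $[S]$, and $\nu=1$. Apply Theorem A and (7).

**Part 3.** Let $R,S\in\mathcal Q\cap\mathcal C_n^N$ have the same normal closure. Apply Lemma 7.2 with $L=1$ and $\alpha=\mathrm{id}$, and put $U=S_0\cup(S\setminus Z_1)$.

The relators in $R$ generate the free abelian group with basis $S$ from Corollary 3.3(1). So for each $s\in S\setminus U$, some $r\in R$ lies in $\langle\!\langle s\rangle\!\rangle$. Estimate (4) uses only (T1) for $s$, and it shows that a reduced picture for $r$ has one vertex.

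Hence $[R]\supseteq[S\setminus U]$. This leaves at most $|\Omega|^{|U|}$ possibilities for $[R]$, so $\log\nu=O(nNe^{-cn})$. Apply (7) and decrease $c$.

**Part 2.** Say that a reduced word has *type $x$* if it begins and ends with the letter $x$. At least $q^{l-3}$ words of length $l\ge3$ have each type.

Split every relator into halves of lengths $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$, and split the indices into three nearly equal groups. The expected number of pairs of relators sharing a first or a second half is $O(N^2q^{-n/2})=o(N)$.

*Even $n$.* Let $U$ be the set of first halves of those relators $uv$ in the first group for which $u$ has type $a_1$ and $v$ has type $a_2$. With probability tending to one, $|U|\ge cN$.

Given $U$, a relator in the third group has the form $uw$, with $u\in U$ and $w$ of type $a_2^{-1}$, with probability at least $c'Nq^{-n/2}$. Since $d>1/4$, the number of such relators tends to infinity in probability. Each can be replaced by
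$$v^{-1}w=(uv)^{-1}(uw)\in\mathcal C_n$$
without changing the normal closure.

*Odd $n$.* Consider relators whose halves both have type $a_1$. Let $U$ be the set of their first halves in the first group, and $V$ the set of their second halves in the second group. With probability tending to one, both sets have at least $cN$ elements.

Given $U$ and $V$, a relator in the third group lies in $UV$ with probability at least $c'N^2q^{-n}$. Since $d>1/3$, the number of such relators tends to infinity in probability. If $uv$ is one, with $uv'$ and $u'v$ in the first two groups, it can be replaced by
$$u'v'=(u'v)(uv)^{-1}(uv')\in\mathcal C_n$$
without changing the normal closure.

In both cases the new word has at least two nonzero coordinates in the basis of Corollary 3.3(1). So it represents no member of $[R]$, and replacing different relators gives different subsets of $\Omega$.

Thus, for every fixed $j$, all but a proportion $o(1)$ of the sets counted in (6) share their normal closure with at least $j$ others. Hence $\limsup I/I_0\le2^kk!/j$ for every $j$. ∎
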